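\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\title[Nilpotence of two-dimensional cycles]{Voevodsky's nilpotence conjecture\\ for two-dimensional cycles}
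\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a $2$-cycle on a product of smooth projective varieties is smash-nilpotent as soon as its images in the products of four factors are. The number four is optimal. It follows that all $2$-cycles of non-zero Beauville degree on an abelian variety are smash-nilpotent. As applications, we prove Voevodsky's nilpotence conjecture for $2$-cycles on varieties which are dominated by a product of curves and have algebraic fourth cohomology, and for all cycles below the middle dimension on Vandermonde intersections of at most eight quadrics.
\end{abstract}

\maketitle

\section{Introduction and statement of results}
Throughout the article, $k$ is an algebraically closed field of arbitrary characteristic. A {\em variety} is a connected smooth projective $k$-scheme. Chow groups and motives have rational coefficients.

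\subsection*{Voevodsky's nilpotence conjecture}
A cycle $z$ on a variety $X$ is {\em smash-nilpotent}, or {\em $\otimes$-nilpotent}, if some external power $z\times\cdots\times z$ is rationally trivial. Such a cycle is numerically trivial, and Voevodsky \cite{Voevodsky} conjectured the converse:

\smallskip

{\it Conjecture $V_i(X)$: every numerically trivial element of $\CH_i(X)$ is $\otimes$-nilpotent.}

\smallskip

We write $V(X)$ for the conjunction of all the $V_i(X)$. Bernardara, Marcolli and Tabuada \cite{BMT} showed that $V(X)$ is equivalent to a conjecture $V_{NC}$ about the dg category of perfect complexes on $X$. This allowed them to reduce $V(X)$ to the case of curves and surfaces for several families of varieties, among them intersections of at most three quadrics. Their work was continued in \cite{OP,Reis}.

The known cases of the conjecture, surveyed by Kahn in \cite{Kahn}, rest essentially on three results.
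\begin{itemize}
\item[(a)] Algebraically trivial cycles are $\otimes$-nilpotent (Voevodsky \cite{Voevodsky}, Voisin \cite{Voisin}).
\item[(b)] Cycles on an oddly finite-dimensional motive are $\otimes$-nilpotent (Kimura \cite{Kimura}). Kahn and Sebastian \cite{KS} applied this to abelian varieties.
\item[(c)] Conjecture $V_1$ holds for varieties dominated by products of curves (Sebastian \cite{Sebastian}). More generally, the $\otimes$-nilpotence of a $1$-cycle on a product can be tested on the products of two factors (Ouriachi and Kahn \cite{Kahn}).
\end{itemize}
None of these applies to a general $2$-cycle on an even motive, such as the part $h^6$ of the motive of an abelian sixfold. These cycles are the subject of this article.

\subsection*{Products}
Let $X=X_1\times\cdots\times X_n$ be a product of varieties. For $I\subset\{1,\ldots,n\}$, let $p_I\colon X\to X_I:=\prod_{a\in I}X_a$ be the projection. Our main result is the following:

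\begin{theorem}\label{thm:products}
\begin{itemize}
\item[(i)] A cycle $z\in\CH_2(X)$ is $\otimes$-nilpotent if and only if $p_{I\ast}z$ is $\otimes$-nilpotent for all $I$ with $|I|\leq4$. Consequently, $V_2(X)$ holds if and only if $V_2(X_I)$ holds for all such $I$.
\item[(ii)] When the motives of the $X_a$ are evenly finite-dimensional, the same statements hold with $|I|\leq2$.
\end{itemize}
\end{theorem}

Item (i) makes no assumption on the factors. Item (ii) applies, for example, to Fermat hypersurfaces of even dimension.

\begin{remark}
The number four is optimal. Let $E$ be an elliptic curve and put $\delta:=\Delta_E-E\times0-0\times E$. The $2$-cycle $\delta\times\delta$ on $E^4$ has image zero in every product of three factors, and its self-intersection number is $4$.
\end{remark}

\begin{remark}
Theorem \ref{thm:products} implies that the modified diagonals $\Gamma^n(S)\in\CH_2(S^n)$ of any surface $S$ are $\otimes$-nilpotent for $n\geq5$. When $S$ has maximal Albanese dimension, this is exactly the range in which they are homologically trivial; see O'Grady \cite{OGrady}. Voisin \cite{Voisin-diag} proved that they vanish for $n$ beyond a bound which depends on $S$.
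\end{remark}

\subsection*{Abelian varieties}
Let $A$ be an abelian variety of dimension $g$. Beauville \cite{Beauville} constructed a decomposition $\CH_i(A)=\bigoplus_s\CH_i(A)_{(s)}$, where $[n]_\ast$ acts by $n^{2i+s}$ on the summand of {\em degree} $s$. Cycles of non-zero degree are numerically trivial.

\begin{theorem}\label{thm:abelian}
Assume that $s\neq0$, and that $i\leq2$ or $g-i-s\leq2$. Then every element of $\CH_i(A)_{(s)}$ is $\otimes$-nilpotent. As a consequence:
\begin{itemize}
\item[(i)] Every $2$-cycle on $A$ differs from its component of degree zero by a $\otimes$-nilpotent cycle.
\item[(ii)] When $g\leq7$, all cycles of positive degree on $A$ are $\otimes$-nilpotent.
\end{itemize}
\end{theorem}

The results (a)--(c) cover the odd degrees and the cases $i\leq1$ or $g-i-s\leq1$. They give item (ii) for $g\leq5$.

\subsection*{Varieties dominated by products of curves}
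Let $b_4(X)$ be the fourth $\ell$-adic Betti number of $X$, and $\rho_2(X)\leq b_4(X)$ the dimension of $\CH_2(X)$ modulo numerical equivalence.

\begin{theorem}\label{thm:dominated}
Let $X$ be a variety which receives a surjective morphism from a product of curves. If $\rho_2(X)=b_4(X)$, then conjecture $V_2(X)$ holds.
\end{theorem}

For instance, $V_2$ holds for every smooth Fermat hypersurface of dimension $\neq4$, and for every product of smooth Fermat hypersurfaces of dimensions $\neq1,2,4$; see Remark \ref{rk:Fermat}. Laterveer's criterion \cite{Laterveer} for $V(X)$ restricts all the even cohomology groups of $X$. Theorem \ref{thm:dominated} restricts only the fourth.

\begin{remark}
Let $X$ be as in Theorem \ref{thm:dominated}. Then $V_0(X)$ and $V_1(X)$ hold by (a) and (c). The Chern character is compatible with external products and with numerical equivalence. Hence conjecture $V_{NC}$ of \cite{BMT} holds on the subspace of $K_0(X)_\bbQ$ spanned by the complexes whose support has dimension at most two.
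\end{remark}

\subsection*{Intersection of quadrics}
Assume that $\mathrm{char}(k)\neq2$. Let $\lambda_0,\ldots,\lambda_m\in k$ be distinct and let $1\leq r<m$. The equations
\begin{equation}\label{eq:Vandermonde}
\lambda_0^ax_0^2+\cdots+\lambda_m^ax_m^2=0,\qquad 0\leq a\leq r-1,
\end{equation}
define a smooth complete intersection $X\subset\bbP^m$ of dimension $n=m-r$. We call it a {\em Vandermonde intersection} of $r$ quadrics.

\begin{theorem}\label{thm:quadrics}
Assume that $2i\neq n$, and that $i\leq2$ or $2i\leq n-r+6$. Then $V_i(X)$ holds. When $r\leq8$, conjecture $V_i(X)$ holds for every $i<n/2$.
\end{theorem}

The new case is that of even $n$, where the results (a)--(c) give the last statement for $r\leq6$.

\begin{remark}[What remains open]
These theorems concern cycles of prescribed dimension or degree. They do not establish the whole of $V(X)$ for any new variety. Nor do we prove $V_2(A)$ for all abelian varieties, because our method says nothing about the numerically trivial elements of $\CH_2(A)_{(0)}$. Beauville's conjectures predict that all numerically trivial cycles of degree $\leq0$ vanish. By Theorem \ref{thm:abelian}, this prediction implies $V_2(A)$ for every $A$, and $V(A)$ for $g\leq7$.
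\end{remark}

\begin{remark}[Method]
The proof of Theorem \ref{thm:products} compares two numbers. For large $N$, any $N$ points of a surface $S$ lie on a curve of genus $g\sim N$. On the other hand, any $2g+1$ values of an even transcendental class of $S$ along a pointed family of curves of genus $g$ have product zero, even when the family has reducible or non-reduced members (Proposition \ref{prop:vanishing}). Since $3N>2g$, the integral of the cube of such a class is nilpotent.

The use of symmetric powers of curves comes from \cite{Voevodsky,Voisin,Kimura}. The reduction to even and odd classes in \S\ref{sec:test} is a multilinear form of Kimura's argument with Young diagrams \cite{Kimura}, in the spirit of Deligne \cite{Deligne}. The truncation in \S\ref{sec:curves} is akin to those of Ayoub--Zucker \cite{AZ} and Pepin Lehalleur \cite{PL}.
\end{remark}

\section{Preliminaries}
\subsection{Chow motives}\label{sub:Chow}
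Let $\Chow(k)$ be the category of Chow motives, $h(X)$ the contravariant motive of $X$, and $\bbL$ the Lefschetz motive. Thus $\CH_i(X)=\Hom(h(X),\bbL^i)$. A point $o\in X$ gives a decomposition $h(X)=\one\oplus h^+(X)$, where $h^+(X)$ is the kernel of $o^\ast$.

A morphism $f$ is {\em $\otimes$-nilpotent} if $f^{\otimes N}=0$ for some $N$. These morphisms form a $\otimes$-ideal. A motive $M$ is {\em evenly} (resp.\ {\em oddly}) {\em finite-dimensional} if $\wedge^NM=0$ (resp.\ $\Sym^NM=0$) for some $N$. We use the following facts.
\begin{itemize}
\item[(M1)] For a pointed curve $(C,o)$ of genus $g$, we have $h^+(C)=h^1(C)\oplus\bbL$. The second summand is given by the cycle $[o]$, the fundamental class $h(C)\to\bbL$ vanishes on $h^1(C)$, and $\Sym^{2g+1}h^1(C)=0$; see \cite[Thm.~4.2]{Kimura}. For a disconnected smooth projective curve, $h^1$ and the genus are defined by summing over the components.
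\item[(M2)] Every numerically trivial endomorphism of a direct summand of the motive of a product of curves is nilpotent under composition \cite[Prop.~7.5]{Kimura}.
\item[(M3)] For an abelian variety $A$ of dimension $g$, we have $h(A)=\bigoplus_{j=0}^{2g}h^j(A)$ with $h^j(A)\simeq\Sym^jh^1(A)$, and $\CH_i(A)_{(s)}=\Hom(h^{2i+s}(A),\bbL^i)$. The motive $h^1(A)$ is a direct summand of $h^1(C)$ for some curve $C$, and is isomorphic to it when $A$ is the Jacobian of $C$. For $j\geq g$, we have $h^j(A)\simeq h^{2g-j}(A)\otimes\bbL^{j-g}$. See \cite{Kunnemann1,Kunnemann2}.
\item[(M4)] For a pointed surface $(S,o)$, we have
$$h^+(S)\simeq h^1(S)\oplus\bbL^{\oplus\rho}\oplus t(S)\oplus h^3(S)\oplus\bbL^2,$$
where $h^1(S)$ and $h^3(S)$ are oddly finite-dimensional. The {\em transcendental part} $t(S)$ satisfies $\Hom(t(S)_\Omega,\bbL)=\Hom(t(S)_\Omega,\bbL^2)=0$ over every algebraically closed field $\Omega\supset k$. See \cite{Murre} and \cite[\S7.2]{KMP}.
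\end{itemize}
The motive $t(S)$ is not known to be finite-dimensional, and we do not assume that it is.

\subsection{Motivic sheaves}\label{sub:DM}
Schemes are either separated and of finite type over $k$, or spectra of field extensions of $k$. Let $\DM(B)$ be the triangulated category of constructible Beilinson motives over $B$, with unit $\bbQ_B$. A subscript denotes pullback. We use the following facts from \cite{CD}.
\begin{itemize}
\item[(D1)] These categories have the six operations, localization triangles, and proper base change. For a closed immersion $i$ of codimension $c$ between smooth $k$-schemes, $i^!\bbQ\simeq\bbQ(-c)[-2c]$ (purity).
\item[(D2)] Over a cofiltered limit of schemes with affine transition maps, $\DM$ is the colimit of the categories at the finite stages (continuity).
\item[(D3)] Pullback along a finite radicial surjection is an equivalence. For a finite \'etale surjection $e$, the unit $\bbQ\to e_\ast\bbQ$ splits. Together with (D1)--(D2), this shows that pullback from a field to its algebraic closure is faithful, and that an object vanishes if all its geometric stalks do.
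\item[(D4)] There is a fully faithful $\otimes$-functor $\Chow(k)\to\DM(k)$ which sends $h(X)$ to the direct image of $\bbQ_X$, and $\bbL$ to $\bbQ(-1)[-2]$. For a variety $X$ of dimension $d$,
$$\Hom(h(X),\bbQ(-c)[n])=H^{2d+n}(X,\bbQ(d-c)).$$
In weights $\leq1$, the motivic cohomology of $X$ consists of $H^0(X,\bbQ(0))=\CH^0(X)$, $H^2(X,\bbQ(1))=\CH^1(X)$, and $H^1(X,\bbQ(1))=k^\times\otimes\CH^0(X)$. The same holds over every algebraically closed extension of $k$.
\end{itemize}
We also need the following result of Guletskii \cite{Guletskii}.
\begin{itemize}
\item[(D5)] Given an exact triangle $M'\to M\to M''$, the object $\Sym^nM$ is an iterated extension of the objects $\Sym^aM'\otimes\Sym^{n-a}M''$, $0\leq a\leq n$.
\end{itemize}

\section{Test functors and $\otimes$-nilpotence}\label{sec:test}
As in \cite[\S3]{BMT}, let $\cM$ be the orbit category of $\Chow(k)$ under $-\otimes\bbL$. It has the same objects as $\Chow(k)$, and $\Hom_\cM(V,W)=\bigoplus_{j\in\bbZ}\Hom(V,W\otimes\bbL^j)$. The $\otimes$-functor $\Chow(k)\to\cM$ is faithful, so $\otimes$-nilpotence can be checked in $\cM$, where $\bbL\simeq\one$.

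A {\em test functor} is a $\bbQ$-linear lax symmetric monoidal functor $H$ from $\cM$ to the category of $\bbZ/2$-graded $\bbQ$-vector spaces, of arbitrary dimension, with the Koszul sign rule. Then $R:=H(\one)$ is a supercommutative ring. Its nilpotent elements form an ideal which contains all odd elements. A morphism $f\colon V_1\otimes\cdots\otimes V_n\to\one$ and elements $v_a\in H(V_a)$ give an element $f(v_1,\ldots,v_n)\in R$.

For a variety $X$, the space $H(X):=H(h(X))$ is a supercommutative $R$-algebra. It has pullbacks, pushforwards, cycle classes and an integral $\int_X\colon H(X)\to R$. These satisfy the identities which hold between the underlying correspondences, such as the projection formula. The subspace $H^+(X):=H(h^+(X))$ is the kernel of the ring homomorphism $o^\ast$, and is therefore an ideal.

\begin{lemma}\label{lem:parity}
Let $f\colon V\otimes W\to\one$ be a morphism, and let $v\in H(V)$ and $w\in H(W)$ be homogeneous. Assume that $v$ is even and $V$ is oddly finite-dimensional, or that $v$ is odd and $V$ is evenly finite-dimensional. Then $f(v,w)$ is nilpotent.
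\end{lemma}
\begin{proof}
The element $v^{\otimes m}\in H(V^{\otimes m})$ lies in $H(\Sym^mV)$ if $v$ is even, and in $H(\wedge^mV)$ if $v$ is odd. It therefore vanishes for large $m$, and so does $f(v,w)^m=\pm f^{\otimes m}(v^{\otimes m},w^{\otimes m})$.
\end{proof}

\begin{proposition}\label{prop:test}
Let $f\colon V_1\otimes\cdots\otimes V_n\to\one$ be a morphism in $\cM$. Assume that $f(v_1,\ldots,v_n)$ is nilpotent for every test functor $H$ and all homogeneous $v_a\in H(V_a)$. Then $f$ is $\otimes$-nilpotent.
\end{proposition}
\begin{proof}
We regard $f^{\otimes m}$ as a morphism with source $V_1^{\otimes m}\otimes\cdots\otimes V_n^{\otimes m}$. For $I\subset[m]:=\{1,\ldots,m\}$, let $e^0_{a,I}$ and $e^1_{a,I}$ be the symmetrizing and antisymmetrizing projectors of the factors of $V_a^{\otimes m}$ indexed by $I$. For $0\leq j\leq n$, consider the following assertion:

\smallskip

$(P_j)$: for all $\epsilon_1,\ldots,\epsilon_j\in\{0,1\}$, there is an $m$ with $f^{\otimes m}\circ\prod_{a\leq j}e^{\epsilon_a}_{a,[m]}=0$.

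\smallskip

\noindent
Since $e^\epsilon_{a,[m]}=e^\epsilon_{a,I}\,e^\epsilon_{a,[m]}$, such a vanishing persists when $m$ increases. We prove $(P_0)$ by descending induction on $j$.

We start with $(P_n)$. Let $T_a^m$ be $\Sym^mV_a$ if $\epsilon_a=0$ and $\wedge^mV_a$ if $\epsilon_a=1$. For $\mu\in\bbN^n$, put $T^\mu:=\bigotimes_aT_a^{\mu_a}$. Define
$$H(V):=\bigoplus_{\mu\in\bbN^n}\Hom_\cM(T^\mu,V),$$
where the summand indexed by $\mu$ has parity $\sum_a\epsilon_a\mu_a$. Let $\iota\colon T^{\mu+\nu}\to T^\mu\otimes T^\nu$ be the canonical inclusion. Define the product of $u\colon T^\mu\to V$ and $u'\colon T^\nu\to V'$ to be
$$(-1)^{\sum_{a>b}\epsilon_a\epsilon_b\mu_a\nu_b}\,(u\otimes u')\circ\iota.$$
This product is associative and unital. Exchanging $T^\mu$ and $T^\nu$ multiplies $\iota$ by $(-1)^{\sum_a\epsilon_a\mu_a\nu_a}$, so the product obeys the Koszul sign rule. Hence $H$ is a test functor. Let $v_a\in H(V_a)$ be the identity of $V_a=T^1_a$. Up to sign, $f(v_1,\ldots,v_n)^m$ is the restriction of $f^{\otimes m}$ to $T^{(m,\ldots,m)}$. The hypothesis therefore gives $(P_n)$.

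Now assume $(P_j)$ and fix $\epsilon_1,\ldots,\epsilon_{j-1}$. Choose an $m$ which works for both values of $\epsilon_j$. Put $N:=m^2$ and $\phi:=f^{\otimes N}\circ\prod_{a<j}e^{\epsilon_a}_{a,[N]}$. For $I\subset[N]$ with $|I|=m$, and for both values of $\epsilon_j$, we have
$$\phi\circ e^{\epsilon_j}_{j,I}=\Big(f^{\otimes N}\circ\prod_{a\leq j}e^{\epsilon_a}_{a,I}\Big)\circ\prod_{a<j}e^{\epsilon_a}_{a,[N]}=0.$$
Let $\bbQ[\fS_N]$ act on $V_j^{\otimes N}$. The right ideal $\{x\mid\phi\circ x=0\}$ contains all conjugates of the symmetrizer and of the antisymmetrizer of $\fS_m$. It thus contains the two-sided ideal they generate. Every Young diagram with $N$ boxes has a row or a column of length at least $m$. By the branching rule, every irreducible representation of $\fS_N$ then contains the trivial or the sign representation of $\fS_m$. The two-sided ideal is therefore all of $\bbQ[\fS_N]$, and $\phi=0$. This proves $(P_{j-1})$.
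\end{proof}

\section{Families of curves}\label{sec:curves}
We call an object $Q\in\DM(B)$ {\em low} if, for every geometric point $\Spec\Omega\to B$,
$$\Hom(Q_\Omega,\bbQ(-c)[n])=0\qquad\text{for all }c\geq1\text{ and }n\in\bbZ.$$
Pullbacks, extensions by zero and extensions of low objects are low. By (D4) and (M1), the unit and the $h^1$ of a curve are low. By (D4) and (M4), so is the transcendental part $t(S)$ of a surface; note that the morphisms given by $\Omega^\times\otimes\CH^0(S_\Omega)$ factor through $\bbL^2$.

Let $\cN(B)\subset\DM(B)$ be the triangulated subcategory generated by the objects $e_!\bbQ_V(-1)$, where $e\colon V\to B$ is separated and of finite type.

\begin{lemma}\label{lem:orthogonal}
Let $B$ be of finite type over $k$. If $Q\in\DM(B)$ is low and $N\in\cN(B)$, then $\Hom(Q,N)=0$.
\end{lemma}
\begin{proof}
We first prove that
\begin{equation}\label{eq:unit}
\Hom(Q,\bbQ_B(-1)[n])=0\qquad\text{for all }n.
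\end{equation}
Assume that $B$ is smooth. For a closed subset $i\colon Z\to B$, put $G(B,Z):=\Hom(Q,i_\ast i^!\bbQ_B(-1)[n])$. For a closed subset $Z'\subset Z$, localization gives an exact sequence
$$G(B,Z')\longrightarrow G(B,Z)\longrightarrow G(B\setminus Z',Z\setminus Z').$$
By purity and continuity, the colimit of the last term over the nowhere dense subsets $Z'\subset Z$ is $\bigoplus_z\Hom(Q_z,\bbQ(-1-c_z)[n-2c_z])$. Here $z$ runs over the generic points of $Z$, and $c_z$ is the codimension of $z$ in $B$. This group vanishes by (D3), because $Q$ is low. So every element of $G(B,Z)$ comes from a nowhere dense closed subset of $Z$. By noetherian induction $G(B,Z)=0$ for all $Z$, and the case $Z=B$ is \eqref{eq:unit}.

For general $B$, we argue by induction on the dimension. We may assume that $B$ is reduced. Let $p\colon Y\to B$ be the disjoint union of smooth alterations of its irreducible components \cite{deJong}. By (D2)--(D3), there is a dense open subset $j\colon U\to B$ over which $\bbQ$ is a direct summand of $p_\ast\bbQ_Y$. Put $Y':=Y\setminus p^{-1}(U)$. Then $j_!\bbQ_U$ is a direct summand of the fibre of $p_\ast\bbQ_Y\to p_\ast\bbQ_{Y'}$. Now \eqref{eq:unit} holds on $Y$ by the smooth case, and on $Y'$ and $B\setminus U$ by induction. By adjunction and localization, it holds on $B$.

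Finally, given $e\colon V\to B$, choose a compactification $\overline e\colon\overline V\to B$ with boundary $\partial V$. Then $e_!\bbQ_V$ is the fibre of $\overline e_\ast\bbQ_{\overline V}\to\overline e_\ast\bbQ_{\partial V}$. The lemma follows from \eqref{eq:unit} on $\overline V$ and on $\partial V$.
\end{proof}

Fix an integer $g\geq0$. We say that a motive $Q$ over an algebraically closed field is {\em of type $g$} if it is the fibre of a morphism $h^1(D)\to\bbQ^{\oplus\delta}$, where $D$ is a smooth projective curve, possibly disconnected, whose genus satisfies $g(D)+\delta\leq g$. Such a $Q$ is an extension of $h^1(D)$ by $\bbQ[-1]^{\oplus\delta}$. Hence it is low, and (M1) and (D5) give $\Sym^MQ=0$ for $M>2g$.

For the rest of this section, $B$ is of finite type over $k$ and $\pi\colon\cC\to B$ is a projective morphism with a section $\sigma$. We assume that each geometric fibre $C$ is connected, is of pure dimension one, and satisfies $\dim H^1(C,\cO_C)\leq g$. The fibres may be reducible or non-reduced. Write $\pi_\ast\bbQ_\cC=\bbQ_B\oplus P$, where $P$ is the kernel of restriction to $\sigma$. The formation of $P$ commutes with base change.

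\begin{lemma}\label{lem:truncation}
There is an exact triangle $Q\to P\to N$ in $\DM(B)$ such that $N\in\cN(B)$ and all geometric stalks of $Q$ are of type $g$.
\end{lemma}
\begin{proof}
We may assume that $B$ is reduced and non-empty. We first construct the triangle over an open subset. Let $\eta$ be a generic point of $B$, and $K$ the perfect closure of its residue field. The normalization $D$ of $(\cC_K)_{\mathrm{red}}$ is smooth over $K$, and $E:=\Spec H^0(D,\cO_D)$ is finite \'etale over $K$. Pullback to $D$ followed by pushforward to $E$ gives a morphism $P_K\to h(E)\otimes\bbL$. By (D2)--(D3), it comes from a morphism
$$P_U\longrightarrow N^U:=e_\ast\bbQ_V(-1)[-2],$$
where $U$ is an irreducible open neighbourhood of $\eta$ and $e\colon V\to U$ is finite \'etale. Let $Q^U$ be its fibre.

Let us compute $Q^U$ over an algebraic closure of $K$. Write $C$ for the reduced fibre, $\nu\colon D\to C$ for its normalization, and $c$ for the number of components of $D$. Put $a:=\sum_{x\in C}(|\nu^{-1}(x)|-1)$. The cone of $\bbQ_C\to\nu_\ast\bbQ_D$ is supported on the singular points, and we obtain an exact triangle $h(C)\to h(D)\to\bbQ^{\oplus a}$. Hence the fibre of $h(C)\to\bbL^{\oplus c}$ is the fibre of a morphism
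$$\bbQ^{\oplus c}\oplus h^1(D)\longrightarrow\bbQ^{\oplus a}.$$
As $C$ is connected, the kernel of $\bbQ^{\oplus c}\to\bbQ^{\oplus a}$ consists of the constants. Removing them, we see that the stalk of $Q^U$ is the fibre of a morphism $h^1(D)\to\bbQ^{\oplus\delta}$, with $\delta=a-c+1$. The sheaf $\nu_\ast\cO_D/\cO_C$ has length at least $a$, so
$$g(D)+\delta\leq\dim H^1(C,\cO_C)\leq g.$$
The last inequality holds because $\dim H^1(\cO)$ cannot increase when a curve is replaced by its reduction. Thus the geometric generic stalk of $Q^U$ is of type $g$.

After shrinking $U$, continuity allows us to descend this description to a scheme which is finite and surjective over $U$. More precisely, we descend the components of $D$ as pointed smooth projective curves, the morphism $h^1(D)\to\bbQ^{\oplus\delta}$, and the isomorphism of its fibre with $Q^U$. All geometric stalks of $Q^U$ are then of type $g$.

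Let $j\colon U\to B$ be the inclusion and $i\colon Z\to B$ its complement. By noetherian induction, there is a triangle $Q^Z\to P_Z\to N^Z$ with the required properties. The composite
$$i_\ast Q^Z\longrightarrow i_\ast P_Z\longrightarrow j_!P_U[1]\longrightarrow j_!N^U[1]$$
vanishes by Lemma \ref{lem:orthogonal}. The composite of its first two arrows therefore lifts to a morphism $i_\ast Q^Z\to j_!Q^U[1]$. Let $Q$ be the fibre of this lift. It restricts to $Q^U$ on $U$ and to $Q^Z$ on $Z$. By the $3\times3$ lemma, there is a morphism $Q\to P$ whose cone is an extension of $i_\ast N^Z$ by $j_!N^U$. This cone belongs to $\cN(B)$.
\end{proof}

\begin{proposition}\label{prop:vanishing}
Let $(S,o)$ be a pointed surface, and $f\colon\cC\to S$ a morphism which contracts $\sigma$ to $o$. Let $W$ be a variety, and $w_1,\ldots,w_M\colon W\to\cC$ morphisms lying over the same morphism $b\colon W\to B$. If $M>2g$, then the composite
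\begin{equation}\label{eq:composite}
\Sym^Mt(S)\longrightarrow h(S^M)\xrightarrow{\;(fw_1,\ldots,fw_M)^\ast\;}h(W)
\end{equation}
is zero in $\Chow(k)$.
\end{proposition}
\begin{proof}
Write $t:=t(S)$. The inclusion $t\to h(S)$ is adjoint to a morphism $\theta\colon t_S\to\bbQ_S$. In turn, $f^\ast\theta$ is adjoint to a morphism $\psi\colon t_B\to\pi_\ast\bbQ_\cC$. Since $t\subset h^+(S)$ and $f\sigma=o$, the morphism $\psi$ takes values in $P$. Let $Q\to P\to N$ be as in Lemma \ref{lem:truncation}. As $t_B$ is low, Lemma \ref{lem:orthogonal} shows that $\psi$ factors through $Q$. All geometric stalks of $\Sym^MQ$ vanish, so $\Sym^MQ=0$ by (D3). Hence $\psi^{\otimes M}$ vanishes on $\Sym^Mt_B$.

For each $a$, the counit of $(\pi^\ast,\pi_\ast)$ gives a morphism
$$u_a\colon b^\ast\pi_\ast\bbQ_\cC=w_a^\ast\pi^\ast\pi_\ast\bbQ_\cC\longrightarrow\bbQ_W$$
with $u_a\circ b^\ast\psi=(fw_a)^\ast\theta$. The composite \eqref{eq:composite} is adjoint to the restriction to $\Sym^Mt_W$ of
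$$(fw_1)^\ast\theta\otimes\cdots\otimes(fw_M)^\ast\theta=(u_1\otimes\cdots\otimes u_M)\circ b^\ast(\psi^{\otimes M}).$$
It is therefore zero in $\DM(k)$, and by (D4) also in $\Chow(k)$.
\end{proof}

\section{Triple products on a surface}
\begin{proposition}\label{prop:triple}
Let $(S,o)$ be a pointed surface and $H$ a test functor. For all even elements $\alpha,\beta,\gamma\in H^+(S)$, the element $\int_S\alpha\beta\gamma\in R$ is nilpotent.
\end{proposition}
\begin{proof}
The expression is symmetric and trilinear. We may thus assume that each argument comes from one summand of the decomposition (M4).

{\bf The odd summands}. If $\alpha$ comes from $h^1(S)$ or $h^3(S)$, Lemma \ref{lem:parity} applies.

{\bf The algebraic summands}. If $\alpha$ comes from a summand $\bbL$ or $\bbL^2$, it is an $R$-multiple of the class of a cycle of positive codimension. By Bertini's theorem, this cycle is a linear combination of cycles $\iota_\ast c$, where $\iota\colon D\to S$ is a smooth connected curve through $o$ and $c\in\CH^\ast(D)$. By the projection formula, it suffices to treat $\int_Dc\cdot\iota^\ast\beta\cdot\iota^\ast\gamma$. Using (M1), write $\iota^\ast\beta=\beta_1+\lambda[o]$, with $\beta_1\in H(h^1(D))$ even and $\lambda\in R$. We have $[o]\cdot\iota^\ast\gamma=0$ because $o^\ast\gamma=0$. The remaining term $\int_Dc\cdot\beta_1\cdot\iota^\ast\gamma$ is nilpotent by Lemma \ref{lem:parity}.

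{\bf The transcendental summand}. It remains to treat the case where all three arguments come from $t(S)$. By polarization, it suffices to prove that $\int_S\tau^3$ is nilpotent for every even $\tau\in H(t(S))$.

Let $\cL$ be a high power of a very ample line bundle, so that $H^1(\cL)$, $H^2(\cL)$ and $H^1(\cL^{-1})$ vanish. Let $B\simeq\bbP^N$ be the hyperplane of $|\cL|$ formed by the curves through $o$. Let $\cC\to B$ be the universal curve, with its section $o$. Every member $C$ of $B$ satisfies $\dim H^0(C,\cO_C)=1$. It is therefore connected, and $\dim H^1(C,\cO_C)$ equals the arithmetic genus $g$. By Riemann--Roch and adjunction,
$$N=\tfrac12(\cL^2-\cL\cdot K_S)+\chi(\cO_S)-2,\qquad 2g=\cL^2+\cL\cdot K_S+2.$$
For a sufficiently high power we obtain
$$3N-2g=\tfrac12\cL^2-\tfrac52\cL\cdot K_S+3\chi(\cO_S)-8>0.$$

Any $N$ points of $S$ lie on a member of $B$. So the $N$-fold fibre product $\cC\times_B\cdots\times_B\cC$ surjects onto $S^N$. Choose an integral closed subscheme of it which is generically finite and surjective over $S^N$, and let $W$ be a smooth projective alteration of this subscheme. We obtain $N$ morphisms $W\to\cC$ over the same morphism to $B$. The induced morphism $q=(q_1,\ldots,q_N)\colon W\to S^N$ has some degree $d>0$.

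Apply Proposition \ref{prop:vanishing} with $M=3N$, using each of these $N$ morphisms three times. Since $\tau$ is even, $\tau^{\otimes3N}$ lies in $H(\Sym^{3N}t(S))$. Hence $\prod_a(q_a^\ast\tau)^3=0$ in $H(W)$, and
$$d\cdot\Big(\int_S\tau^3\Big)^N=\int_W\prod_{a=1}^N(q_a^\ast\tau)^3=0.\qedhere$$
\end{proof}

\section{Proof of Theorem~\ref{thm:products}}
Choose points $o_a\in X_a$. They give a decomposition $h(X)=\bigoplus_IM_I$, with $M_I:=\bigotimes_{a\in I}h^+(X_a)$. Let $\pi_I$ be the projector onto $M_I$.

{\bf Item (i)}. We claim that
\begin{equation}\label{eq:claim}
\text{every morphism }M_I\to\bbL^2\text{ with }|I|\geq5\text{ is }\otimes\text{-nilpotent.}
\end{equation}
Equivalently, $z\circ\pi_I$ is $\otimes$-nilpotent for every $z\in\CH_2(X)$. By linearity and \cite{deJong}, we may assume that $z=f_\ast[S]$ for a surface $S$ and a morphism $f=(f_a)\colon S\to X$. Choose a point $o\in S$. Changing the points $o_a$ changes $z\circ\pi_I$ by an algebraically trivial cycle, which is $\otimes$-nilpotent. So we may also assume that $o_a=f_a(o)$.

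We apply Proposition \ref{prop:test} to the restriction of $z$ to $M_I$. Let $H$ be a test functor and let $v_a\in H^+(X_a)$, $a\in I$, be homogeneous. The value of $z$ on these elements is
\begin{equation}\label{eq:value}
\int_S\prod_{a\in I}f_a^\ast v_a,
\end{equation}
and each factor $f_a^\ast v_a$ lies in the ideal $H^+(S)$. If the number of odd $v_a$ is odd, then \eqref{eq:value} is odd and has square zero. Otherwise, group the odd factors in pairs. Up to sign, the integrand becomes a product of at least $|I|/2>2$ even elements of $H^+(S)$, and hence a product of three such elements. By Proposition \ref{prop:triple}, \eqref{eq:value} is nilpotent. This proves \eqref{eq:claim}.

Now let $z\in\CH_2(X)$, and write $z=\sum_Iz\circ\pi_I$. The term $z\circ\pi_I$ is the image of $p_{I\ast}z$ under a correspondence. Thus, by \eqref{eq:claim}, $z$ is $\otimes$-nilpotent whenever the cycles $p_{I\ast}z$ with $|I|\leq4$ are. The converse holds because pushforward preserves $\otimes$-nilpotence. The statement about $V_2$ follows, since pushforward also preserves numerical triviality and each $p_I$ has a section.

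{\bf Item (ii)}. It suffices to prove \eqref{eq:claim} for $|I|\geq3$. If one of the $v_a$ is odd, then \eqref{eq:value} is nilpotent by Lemma \ref{lem:parity}. If all are even, Proposition \ref{prop:triple} applies directly. \qed

\section{Proof of Theorem~\ref{thm:abelian}}
By (M3), the case $i\leq2$ amounts to the following statement:
\begin{equation}\label{eq:abelian}
\text{every morphism }h^j(A)\to\bbL^i\text{ with }i\leq2\text{ and }j\neq2i\text{ is }\otimes\text{-nilpotent.}
\end{equation}
For an elliptic curve $E$, the motive $h^j(A)\otimes\bbL$ is a direct summand of $h^{j+2}(A\times E)$. We may therefore assume that $i=2$. By (M3), we may also replace $h^j(A)$ by $h^1(C)^{\otimes j}$, where $C$ is a curve.

For $j\geq5$ the assertion follows from \eqref{eq:claim}, as $h^1(C)$ is a direct summand of $h^+(C)$. For $j=3$, the motive $h^1(C)^{\otimes3}$ is oddly finite-dimensional, and we apply \cite[Prop.~6.1]{Kimura}. For $j=2$, the group $\CH_2(C^2)$ is spanned by the fundamental class, which vanishes on $h^1(C)^{\otimes2}$. For $j\leq1$, we have $\CH_2(C^j)=0$. This proves \eqref{eq:abelian}, and with it item (i).

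The Fourier transform is an isomorphism $\CH_i(A)_{(s)}\simeq\CH_{g-i-s}(\widehat A)_{(s)}$; see \cite{Beauville}. Both it and its inverse are given by correspondences, so they preserve $\otimes$-nilpotence. This gives the case $g-i-s\leq2$.

For item (ii), recall that cycles of odd degree are $\otimes$-nilpotent by \cite{KS}. If $s\geq2$ and $g\leq7$, then $i+(g-i-s)\leq5$. One of $i$ and $g-i-s$ is therefore at most $2$. \qed

\section{Proof of Theorem~\ref{thm:dominated}}
Let $Y\to X$ be a surjective morphism from a product of curves. Then there are morphisms $\iota\colon h(X)\to h(Y)$ and $p\colon h(Y)\to h(X)$ with $p\iota=1$. By (M1), we have a Chow--K\"unneth decomposition $h(Y)=\bigoplus_jh^j(Y)$, with projectors $\pi^j$. For a curve $C$, the motives $h^0(C)$, $h^1(C)$ and $h^2(C)$ are the $h^0$ of a point, the $h^1$ of the Jacobian, and the $h^2$ of an elliptic curve. So $h^j(Y)$ is a sum of direct summands of motives $h^j(A)$, for abelian varieties $A$.

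Let $z\colon h(X)\to\bbL^2$ be numerically trivial, and write $\equiv$ for equality modulo $\otimes$-nilpotent morphisms. By \eqref{eq:abelian},
$$z=\sum_jz\,p\,\pi^j\iota\equiv z\circ e,\qquad\text{where }e:=p\,\pi^4\iota.$$
In $\ell$-adic cohomology, $e$ acts as the projector onto $H^4(X)$.

Since $\rho_2(X)=b_4(X)$, there are morphisms $c_a\colon\bbL^2\to h(X)$ and $d_a\colon h(X)\to\bbL^2$, for $1\leq a\leq b_4(X)$, such that $d_ac_b=\delta_{ab}$. The classes of the $c_a$ form a basis of $H^4(X)$. Hence $q:=\sum_ac_ad_a$ also acts as the projector onto $H^4(X)$. So $e-q$ is homologically trivial, and $(e-q)^N=0$ for some $N$ by (M2).

Finally, $z\circ q=0$ because $z$ is numerically trivial. Thus $z\equiv z\circ(e-q)$, and by iteration $z\equiv z\circ(e-q)^N=0$. \qed

\section{Proof of Theorem~\ref{thm:quadrics}}
We recall a construction of Terasoma \cite{Terasoma}. Put $F(T):=\prod_j(T-\lambda_j)$. By Lagrange interpolation, $\sum_jP(\lambda_j)/F'(\lambda_j)=0$ for every polynomial $P$ of degree less than $m$. Comparing dimensions, the solutions of the linear system $\sum_j\lambda_j^ay_j=0$, $0\leq a<r$, are exactly the vectors $(P(\lambda_j)/F'(\lambda_j))_j$ with $\deg P\leq n$. After rescaling the coordinates, we thus have
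$$X=\{[x_0:\cdots:x_m]\mid x_j^2=P(\lambda_j)\text{ for all }j,\text{ for some }P\text{ with }\deg P\leq n\}.$$
Let $C\subset\bbP^m$ be the curve defined in the same way with $n=1$. A point of $C$ has at most one vanishing coordinate. Coordinatewise multiplication therefore defines a morphism $\phi\colon C^n\to X$. It is surjective, as one sees by writing $P$ as a product of $n$ polynomials of degree at most one.

The group $G:=\{\pm1\}^{m+1}/\{\pm1\}$ acts on $C$ and on $X$, and $C/G=\bbP^1$. The morphism $\phi$ is invariant under $\fS_n$, and is equivariant for the multiplication $G^n\to G$. Hence, for each character $\chi$ of $G$, the isotypic part $h(X)_\chi$ is a direct summand of $\Sym^n(h(C)_\chi)$.

For trivial $\chi$, this symmetric power is $h(\bbP^n)$, on which numerically trivial cycles vanish. For non-trivial $\chi$, the curve $C/\ker\chi$ is a double cover of $\bbP^1$ with at most $m+1$ branch points. Its Jacobian $J$ has dimension $g$ with $2g\leq m-1=n+r-1$. We have $h(C)_\chi\simeq h^1(J)$, so $\Sym^n(h(C)_\chi)\simeq h^n(J)$.

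It remains to prove that every morphism $h^n(J)\to\bbL^i$ is $\otimes$-nilpotent. For $i\leq2$ this is \eqref{eq:abelian}. Suppose that $i\geq3$ and $2i\leq n-r+6$, and put $i':=i-n+g$. Then
$$2i'\leq(n-r+6)-2n+(n+r-1)=5.$$
So $i'\leq2$, and in particular $n>g$. By (M3),
$$\Hom(h^n(J),\bbL^i)\simeq\Hom(h^{2g-n}(J),\bbL^{i'}),$$
and this isomorphism respects $\otimes$-nilpotence. Since $2i\neq n$, we have $2i'\neq2g-n$, and \eqref{eq:abelian} applies. This proves the first statement.

For the second statement, let $r\leq8$ and $i<n/2$. If $n$ is even, then $2i\leq n-2\leq n-r+6$, and the first statement applies. If $n$ is odd, all cycles on $h^n(J)$ are $\otimes$-nilpotent by \cite{KS}. \qed

\begin{remark}\label{rk:Fermat}
The construction of $\phi$ is unchanged if the squares in \eqref{eq:Vandermonde} are replaced by $d$-th powers, with $d$ invertible in $k$. The case $r=1$ shows that every smooth Fermat hypersurface receives a surjective morphism from a product of curves. For a product of smooth hypersurfaces of dimensions $\neq1,2,4$, the Lefschetz hyperplane theorem shows that $H^4$ is spanned by products of hyperplane classes, and that $\rho_2=b_4$. Theorem \ref{thm:dominated} therefore applies to such products of Fermat hypersurfaces. For a single hypersurface of dimension at most two, $V_2$ is trivial.
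\end{remark}

\begin{thebibliography}{99}
\bibitem{AZ} J.~Ayoub and S.~Zucker, {\em Relative Artin motives and the reductive Borel--Serre compactification of a locally symmetric variety}. Invent. Math. {\bf 188} (2012), 277--427.
\bibitem{Beauville} A.~Beauville, {\em Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne}. Math. Ann. {\bf 273} (1986), 647--651.
\bibitem{BMT} M.~Bernardara, M.~Marcolli and G.~Tabuada, {\em Some remarks concerning Voevodsky's nilpotence conjecture}. J. Reine Angew. Math. {\bf 738} (2018), 299--312.
\bibitem{CD} D.-C.~Cisinski and F.~D\'eglise, {\em Triangulated categories of mixed motives}. Springer Monographs in Mathematics, 2019.
\bibitem{Deligne} P.~Deligne, {\em Cat\'egories tensorielles}. Mosc. Math. J. {\bf 2} (2002), 227--248.
\bibitem{Guletskii} V.~Guletskii, {\em Finite-dimensional objects in distinguished triangles}. J. Number Theory {\bf 119} (2006), 99--127.
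\bibitem{deJong} A.~J.~de Jong, {\em Smoothness, semi-stability and alterations}. Publ. Math. IH\'ES {\bf 83} (1996), 51--93.
\bibitem{Kahn} B.~Kahn, {\em Some remarks on the smash-nilpotence conjecture}. arXiv:2311.14362.
\bibitem{KMP} B.~Kahn, J.~Murre and C.~Pedrini, {\em On the transcendental part of the motive of a surface}. In: Algebraic cycles and motives, Vol.~2, London Math. Soc. Lecture Note Ser. {\bf 344} (2007), 143--202.
\bibitem{KS} B.~Kahn and R.~Sebastian, {\em Smash-nilpotent cycles on abelian $3$-folds}. Math. Res. Lett. {\bf 16} (2009), 1007--1010.
\bibitem{Kimura} S.-I.~Kimura, {\em Chow groups are finite dimensional, in some sense}. Math. Ann. {\bf 331} (2005), 173--201.
\bibitem{Kunnemann1} K.~K\"unnemann, {\em A Lefschetz decomposition for Chow motives of abelian schemes}. Invent. Math. {\bf 113} (1993), 85--102.
\bibitem{Kunnemann2} K.~K\"unnemann, {\em On the Chow motive of an abelian scheme}. In: Motives, Proc. Sympos. Pure Math. {\bf 55}, Part~1 (1994), 189--205.
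\bibitem{Laterveer} R.~Laterveer, {\em Some new examples of smash-nilpotent algebraic cycles}. Glasg. Math. J. {\bf 59} (2017), 623--634.
\bibitem{Murre} J.~Murre, {\em On the motive of an algebraic surface}. J. Reine Angew. Math. {\bf 409} (1990), 190--204.
\bibitem{OGrady} K.~O'Grady, {\em Computations with modified diagonals}. Rend. Lincei Mat. Appl. {\bf 25} (2014), 249--274.
\bibitem{OP} M.~Ornaghi and L.~Pertusi, {\em Voevodsky's conjecture for cubic fourfolds and Gushel--Mukai fourfolds via noncommutative K3 surfaces}. J. Noncommut. Geom. {\bf 13} (2019), 499--515.
\bibitem{PL} S.~Pepin Lehalleur, {\em Triangulated categories of relative $1$-motives}. Adv. Math. {\bf 347} (2019), 473--596.
\bibitem{Reis} J.~F.~Reis, {\em A refinement of some previous results of Bernardara--Marcolli--Tabuada and Ornaghi--Pertusi}. arXiv:2206.08893.
\bibitem{Sebastian} R.~Sebastian, {\em Smash nilpotent cycles on varieties dominated by products of curves}. Compos. Math. {\bf 149} (2013), 1511--1518.
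\bibitem{Terasoma} T.~Terasoma, {\em Complete intersections of hypersurfaces: the Fermat case and the quadric case}. Japan. J. Math. {\bf 14} (1988), 309--384.
\bibitem{Voevodsky} V.~Voevodsky, {\em A nilpotence theorem for cycles algebraically equivalent to zero}. Internat. Math. Res. Notices 1995, no.~4, 187--198.
\bibitem{Voisin} C.~Voisin, {\em Remarks on zero-cycles of self-products of varieties}. In: Moduli of vector bundles, Lecture Notes in Pure and Appl. Math. {\bf 179} (1996), 265--285.
\bibitem{Voisin-diag} C.~Voisin, {\em Some new results on modified diagonals}. Geom. Topol. {\bf 19} (2015), 3307--3343.
\end{thebibliography}

\end{document}
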